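# Approximate degree of compositions on the Hamming cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that approximate degree is multiplicative under composition up to universal constants. Namely, $\widetilde{\deg}(f\circ g)\geq\frac1{2500}\widetilde{\deg}(f)\,\widetilde{\deg}(g)$ for all total or partial Boolean functions $f$ and $g$. Together with Sherstov's upper bound, this settles the composition conjecture. The proof uses duality to construct a closed curve of probability measures adapted to $g$, and continues this curve analytically to bound the complex heat flow of the outer approximant. The same method gives a composition theorem for the approximate $\gamma_2$ norm, valid for every inner matrix whose approximate norm is at least a large constant multiple of $\log^2 (2n)$, where $n$ is the arity of the outer function.

## 1. Introduction

Fix $n\in\mathbb N$. For $A\subseteq\{1,\ldots,n\}$ and $\varepsilon\in\{-1,1\}^n$, write $w_A(\varepsilon)=\prod_{j\in A}\varepsilon_j$. A function $F:\{-1,1\}^n\to\mathbb C$ has a unique expansion $F=\sum_A\widehat F(A)w_A$, and its degree is the largest $|A|$ with $\widehat F(A)\neq0$. We denote by $\|F\|_\infty$ the maximum of $|F|$ on the cube and by $\mathsf{Rad}_\ell F$ the part of the expansion with $|A|=\ell$. If $F$ is identified with its multilinear extension, the heat flow in complex time is
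$$z^\Delta F(\varepsilon)=F(z\varepsilon)=\sum_{\ell=0}^n z^\ell\,\mathsf{Rad}_\ell F(\varepsilon),\qquad z\in\mathbb C. \tag{1}$$

Let $f$ be a function from a subset $\mathrm{dom}(f)\subseteq\{-1,1\}^n$ to $[-1,1]$. We call $f$ Boolean if its values are $\pm1$, and total if $\mathrm{dom}(f)$ is the whole cube. For $\eta\geq0$, let $\deg_\eta(f)$ be the least degree of a function $p:\{-1,1\}^n\to[-1,1]$ with $|p-f|\leq\eta$ on $\mathrm{dom}(f)$. The *approximate degree* of $f$ is
$$\widetilde{\deg}(f)=\deg_{1/3}(f).$$
For Boolean $f$, replacing $1/3$ by another constant in $(0,1)$ changes this quantity by at most a constant factor. If $g$ is a Boolean function of $m$ variables, the composition
$$f\circ g\,(x^1,\ldots,x^n)=f\big(g(x^1),\ldots,g(x^n)\big),\qquad x^1,\ldots,x^n\in\{-1,1\}^m,$$
is defined at every point where the right hand side makes sense.

Our aim is to determine the order of $\widetilde{\deg}(f\circ g)$. The approach comes from work of Eskenazis and Ivanisvili [EI20], who trace it to an argument of Figiel (see [MS86, Theorem 14.6]). They regard the orbit (1) of a low degree function as a polynomial in one variable and apply an extremal inequality to it. The Hahn–Banach and Riesz representation theorems turn that inequality into a measure, and averaging the orbit against the measure gives an estimate independent of the dimension.

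We adapt this scheme in two ways. First, duality is used to construct the orbit itself, so that it reflects the difficulty of approximating $g$. Second, we average against *probability* measures in the complex plane, which can be done in all $n$ blocks at no cost.

Section 1.1 contains the results on approximate degree, and Section 1.2 their counterpart for matrices. The proofs are in Sections 2 and 3 respectively.

### 1.1. Estimates for approximate degree

**1.1.1. The composition conjecture.** Sherstov [She13c] proved that $\widetilde{\deg}(f\circ g)\leq C\,\widetilde{\deg}(f)\,\widetilde{\deg}(g)$ for all total Boolean functions, where $C$ is a universal constant. The composition conjecture asserts a matching lower bound; see [BBGK18, CKM+23] and the survey [BT22]. We prove it.

**Theorem 1.** *For all Boolean functions $f$ and $g$, total or not,*
$$\widetilde{\deg}(f\circ g)\geq\frac1{2500}\,\widetilde{\deg}(f)\,\widetilde{\deg}(g). \tag{2}$$

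The case $f=\mathrm{AND}$, $g=\mathrm{OR}$ goes back to Nisan and Szegedy [NS94] and was resolved by Bun and Thaler [BT13] and by Sherstov [She13a]. Ben-David, Bouland, Garg and Kothari [BBGK18] treated $f=\mathrm{OR}$ with arbitrary $g$, and symmetric $f$ up to a logarithmic factor. Certain recursively defined functions were treated in [CKM+24].

For arbitrary total $f$ and $g$, the strongest earlier lower bounds known to us have the orders
$$\widetilde{\deg}(f)\deg_\pm(g),\qquad \frac{\widetilde{\deg}(f)^2}{n}\,\widetilde{\deg}(g),\qquad \frac{\sqrt{\mathrm{bs}(f)}}{(\log n)^{O(1)}}\,\widetilde{\deg}(g),$$
where $\deg_\pm$ is threshold degree and $\mathrm{bs}$ is block sensitivity. They are due to [She13b, Lee09], [She12] and [CKM+23] respectively. Each can be polynomially smaller than (2).

For comparison, quantum query complexity is multiplicative up to constants [Rei11], while randomized query complexity of partial functions is not [BB20a].

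**1.1.2. A growth bound for the complex heat flow.** By [EI20, Theorem 1], a function of degree at most $d$ satisfies $\|z^\Delta F\|_\infty\leq T_d(z)\|F\|_\infty$ for $z\geq1$, where $T_d$ is the Chebyshev polynomial. Conversely, a bound $e^{O(d)}$ for the flow on a circle of fixed radius larger than 1 gives an approximation of degree $O(d)$. Theorem 1 therefore follows from the next statement.

**Theorem 2.** *Let $g$ be a nonconstant Boolean function of $m$ variables and let $k=\widetilde{\deg}(g)$. There exist probability measures $\nu_1$ on $g^{-1}(1)$ and $\nu_{-1}$ on $g^{-1}(-1)$ with the following property. For every $n\in\mathbb N$ and every $P:(\{-1,1\}^m)^n\to\mathbb C$ of degree at most $D$, the function*
$$F(\varepsilon)=\int P\,\mathrm d(\nu_{\varepsilon_1}\otimes\cdots\otimes\nu_{\varepsilon_n}),\qquad\varepsilon\in\{-1,1\}^n, \tag{3}$$
*satisfies*
$$\forall\,|z|\geq1,\qquad \|z^\Delta F\|_\infty\leq e^{27|z|D/k}\,\|P\|_\infty. \tag{4}$$

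The measures do not depend on $n$, $D$ or $P$. Hard distributions that work for all costs at once appear in the minimax theorem of Ben-David and Blais [BB20b].

Averaging over the blocks as in (3) also underlies the dual block method [SZ09, Lee09, She13b]. There the two measures have equal low order moments, so in general they cannot be supported exactly on the level sets of $g$. In Theorem 2 the supports are exact, and (4) takes the place of equality of moments.

**1.1.3. Other error parameters.** Since the supports are exact, the outer function may be real valued and the error may be close to 0 or to 1.

**Corollary 3.** *Let $g$ be a nonconstant Boolean function and let $f$ take values in $[-1,1]$. For every $\eta\geq0$ and $\delta\in(0,1)$,*
$$\deg_\eta(f\circ g)\geq\frac{\widetilde{\deg}(g)}{80}\Big(\deg_{\eta+\delta}(f)-\log_2\frac4\delta\Big). \tag{5}$$

When $f$ is parity, $\delta=2^{-n/2}$ and $\eta=1-2\delta$, this recovers the XOR lemma for approximate degree from [She12].

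### 1.2. Estimates for the approximate factorization norm

Let $X,Y$ be finite sets. For a matrix $B:X\times Y\to\mathbb C$, put
$$\gamma_2(B)=\max\Big\{\Big|\sum_{x,y}B(x,y)\,a_xM_{xy}b_y\Big|:\ \|a\|_2,\ \|b\|_2,\ \|M\|_{\ell_2\to\ell_2}\leq1\Big\}. \tag{6}$$
This is the Schur multiplier norm of $B$, which equals its Hilbert space factorization norm [Pis01, Chapter 5].

For a sign matrix $G$, possibly partially defined, let $\widetilde\gamma_2(G)$ be the least $\gamma_2(B)$ over matrices with entries in $[-1,1]$ that satisfy $|B-G|\leq1/3$ wherever $G$ is defined. Up to constants, $\log\widetilde\gamma_2(G)$ is a lower bound for the quantum communication complexity of $G$, even with shared entanglement [LS09].

For $G:X\times Y\to\{-1,1\}$, the matrix $f\circ G$ on $X^n\times Y^n$ has entries $f\big(G(x_1,y_1),\ldots,G(x_n,y_n)\big)$.

**Theorem 4.** *There exist universal constants $c,C\in(0,\infty)$ with the following property. If $f$ is a nonconstant Boolean function of $n$ variables and $G:X\times Y\to\{-1,1\}$ satisfies $\widetilde\gamma_2(G)\geq C\log^2(2n)$, then*
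$$\log\widetilde\gamma_2(f\circ G)\geq c\,\widetilde{\deg}(f)\,\log\widetilde\gamma_2(G). \tag{7}$$

The earlier results of this kind known to us either impose structural, spectral or discrepancy conditions on $G$ [She11, SZ09, LZ10], or concern particular outer functions [She12, BBGK18].

Some lower bound on $\widetilde\gamma_2(G)$ is necessary in Theorem 4. Indeed, equality matrices have bounded $\gamma_2$ norm, and a conjunction of equalities is again an equality. We do not know whether a large constant would suffice.

## 2. Estimates for approximate degree

We identify measures on a finite set with functions on it, and use the bilinear pairing $\langle\alpha,h\rangle=\sum_x\alpha(x)h(x)$. The unit circle is denoted by $\mathbb T$ and its normalized arc length by $\mathsf m$.

Throughout this section, $g$ is a nonconstant Boolean function of $m$ variables and
$$k=\widetilde{\deg}(g)\geq1,\qquad\lambda=\frac3k,\qquad r=e^{-\lambda}.$$
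The Poisson kernel of the point $r$ is
$$\Pi(\zeta)=\frac{1-r^2}{|1-r\zeta|^2}=\frac{(1-r^2)\,\zeta}{(1-r\zeta)(\zeta-r)},\qquad\zeta\in\mathbb T. \tag{8}$$

Let $\mathcal A$ be the space of finite sums
$$H(x,\zeta)=\sum_{j\geq0}q_j(x)\zeta^j,\qquad q_j:\{-1,1\}^m\to\mathbb C,\quad\deg q_j\leq j.$$
It is an algebra. The next lemma uses this to pass to $\arg H$, which is bounded however large $H$ may be.

**Lemma 5.** *There is no $H\in\mathcal A$ such that $\operatorname{Re}H>0$ on $\{-1,1\}^m\times\mathbb T$ and*
$$\forall\,x\in\mathrm{dom}(g),\qquad g(x)\operatorname{Im}H(x,r)>4\operatorname{Re}H(x,r). \tag{9}$$

*Proof.* Suppose that such an $H$ exists. By the minimum principle, $\operatorname{Re}H(x,\zeta)>0$ for $|\zeta|\leq1$. Hence the principal logarithm
$$\log H(x,\zeta)=\sum_{j\geq0}a_j(x)\zeta^j$$
is holomorphic in $\zeta$ near the closed unit disc.

The coefficient $q_0$ is a constant. Expanding $\log\big(1+\sum_{j\geq1}q_j\zeta^j/q_0\big)$ near $\zeta=0$ shows that $a_j$ is a linear combination of products $q_{j_1}\cdots q_{j_s}$ with $j_1+\cdots+j_s=j$. Thus $\deg a_j\leq j$.

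The function $u=\frac2\pi\operatorname{Im}\log H$ is harmonic in $\zeta$ and satisfies $|u|\leq1$. By (9),
$$\forall\,x\in\mathrm{dom}(g),\qquad g(x)u(x,r)>\frac2\pi\arctan4>\frac56. \tag{10}$$
On $\mathbb T$, consider the kernel
$$K(\zeta)=|1-r^k\zeta^k|^2\,\Pi(\zeta)=(1-r^2)\Big|\sum_{j=0}^{k-1}r^j\zeta^j\Big|^2.$$
It is a nonnegative trigonometric polynomial of degree $k-1$ with integral $1-r^{2k}$. Therefore
$$p(x)=\int_{\mathbb T}u(x,\zeta)K(\zeta)\,\mathrm d\mathsf m(\zeta)$$
has degree at most $k-1$ and takes values in $[-1,1]$. Since $r^k=e^{-3}$, the Poisson formula gives
$$|p(x)-u(x,r)|\leq\int_{\mathbb T}|K-\Pi|\,\mathrm d\mathsf m\leq2r^k+r^{2k}<\frac16.$$
Together with (10), this yields $gp>2/3$ on $\mathrm{dom}(g)$, contradicting the definition of $k$. $\square$

Dualizing Lemma 5 produces the orbit that we need.

**Proposition 6.** *There exist a probability measure $\beta$ on $\mathrm{dom}(g)$ with $\langle\beta,g\rangle=0$ and complex measures $(\mu_\theta)_{\theta\in\mathbb C}$ on $\{-1,1\}^m$ such that:*

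*(i) for every $A\subseteq\{1,\ldots,m\}$, the function $\theta\mapsto\langle\mu_\theta,w_A\rangle$ is a trigonometric polynomial of degree at most $|A|$;*

*(ii) for every $\theta\in\mathbb R$, $\mu_\theta$ is a probability measure;*

*(iii) $\mu_{\pm i\lambda}=\beta\pm\frac i4\beta g$, where $\beta$ and $\beta g$ are extended by zero outside $\mathrm{dom}(g)$.*

*Proof.* Let $Z$ be the disjoint union of $\{-1,1\}^m\times\mathbb T$ and $\mathrm{dom}(g)$. To each $H\in\mathcal A$ associate the continuous real function on $Z$ that equals $\operatorname{Re}H$ on the first part and
$$\tfrac14g(x)\operatorname{Im}H(x,r)-\operatorname{Re}H(x,r)$$
on the second.

These functions form a real linear subspace. By Lemma 5, it misses the open convex cone of strictly positive functions. By the Hahn–Banach and Riesz representation theorems, it is annihilated by a nonzero nonnegative measure on $Z$. Call the two parts of this measure $\sigma$ and $\beta$, and put $\alpha=\beta+\frac i4\beta g$. Applying the annihilation to $H$ and to $iH$ gives
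$$\forall\,H\in\mathcal A,\qquad\int H\,\mathrm d\sigma=\langle\alpha,H(\cdot,r)\rangle. \tag{11}$$

The choice $H=1$ shows that $\langle\beta,g\rangle=0$ and that $\sigma$ and $\beta$ have the same mass. We normalize this mass to be 1.

The choice $H=\zeta^j$ shows that the marginal of $\sigma$ on $\mathbb T$ has moments $r^j$ for $j\geq0$. Being a real measure, it equals $\Pi\,\mathrm d\mathsf m$. We can therefore write
$$\sigma(\{x\}\times\mathrm d\zeta)=\mu(x,\zeta)\,\Pi(\zeta)\,\mathrm d\mathsf m(\zeta),$$
where $\mu(\cdot,\zeta)$ is a probability measure for almost every $\zeta$.

Fix $A\subseteq\{1,\ldots,m\}$ and define the bounded functions
$$M_A(\zeta)=\langle\mu(\cdot,\zeta),w_A\rangle,\qquad v(\zeta)=\zeta^{|A|}M_A(\zeta)-r^{|A|}\langle\alpha,w_A\rangle.$$
Taking $H=w_A\zeta^{|A|+j}$ in (11), we get $\int\zeta^jv\,\Pi\,\mathrm d\mathsf m=0$ for every $j\geq0$. Thus $v\Pi=\zeta\psi$ for some $\psi$ in the Hardy space $H^\infty$ of the disc. By (8),
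$$v(\zeta)=\frac{(1-r\zeta)(\zeta-r)}{1-r^2}\,\psi(\zeta).$$
So $v\in H^\infty$ and $v(r)=0$.

In particular, $M_A$ has no Fourier coefficients of index less than $-|A|$. Since $M_A$ is real, it has none of index greater than $|A|$ either. Hence $M_A$ agrees almost everywhere with a Laurent polynomial with exponents in $[-|A|,|A|]$, which we also denote by $M_A$. The identity $v(r)=0$ then reads $M_A(r)=\langle\alpha,w_A\rangle$.

Now define
$$\mu_\theta(x)=2^{-m}\sum_AM_A(e^{i\theta})\,w_A(x).$$
Property (i) holds by construction. Property (ii) holds for almost every real $\theta$, hence for all real $\theta$ by continuity. Finally $\mu_{i\lambda}=\alpha$, and $\mu_{-i\lambda}=\overline\alpha$ because $\mu_\theta$ is real on the real axis. $\square$

To reach the measures $\beta+z\beta g$, we must extrapolate from the two points $\pm i\lambda$. The next lemma does so with a probability measure. Its proof is the positivity argument familiar from Sidon's proof of Bohr's inequality [Sid27].

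**Lemma 7.** *Let $\lambda>0$, $\rho\geq1$ and $|z|\leq\rho$. There exists a probability measure $\tau_z$ on the circle $|\theta|=9\rho\lambda$ such that every function $h$ holomorphic near the disc $|\theta|\leq9\rho\lambda$ satisfies*
$$\int h\,\mathrm d\tau_z=\frac{h(i\lambda)+h(-i\lambda)}2+4z\,\frac{h(i\lambda)-h(-i\lambda)}{2i}. \tag{12}$$

*Proof.* Let $c_j$ be the right hand side of (12) for $h(\theta)=\big(\theta/(9\rho\lambda)\big)^j$. Then $c_0=1$. For each $j$ at most one of the two terms is nonzero, so $|c_j|\leq4\rho(9\rho)^{-j}$ and
$$\sum_{j\geq1}|c_j|\leq\frac{4\rho}{9\rho-1}\leq\frac12.$$
It follows that $1+2\operatorname{Re}\sum_{j\geq1}c_j\zeta^{-j}$ is a probability density on $\mathbb T$ whose $j$-th moment is $c_j$ for every $j\geq0$. Its image under $\zeta\mapsto9\rho\lambda\zeta$ satisfies (12) for monomials. The general case follows from the uniform convergence of the Taylor series. $\square$

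*Proof of Theorem 2.* Let $\beta$ and $\mu_\theta$ be given by Proposition 6, and put $\nu_{\pm1}=\beta\pm\beta g$. These measures are nonnegative and supported on $g^{-1}(\pm1)$. They have mass 1 because $\langle\beta,g\rangle=0$.

Assume that $\|P\|_\infty\leq1$ and define on $\mathbb C^n$ the function
$$\Gamma(\theta)=\langle\mu_{\theta_1}\otimes\cdots\otimes\mu_{\theta_n},P\rangle=\sum_{|A_1|+\cdots+|A_n|\leq D}\widehat P(A_1,\ldots,A_n)\prod_{j=1}^n\langle\mu_{\theta_j},w_{A_j}\rangle.$$
By (i), $\Gamma$ is a finite linear combination of exponentials $e^{i\langle\xi,\theta\rangle}$ with $\xi\in\mathbb Z^n$ and $\|\xi\|_1\leq D$. By (ii), $|\Gamma|\leq1$ on $\mathbb R^n$.

Fix $a,b\in\mathbb R^n$. The function $s\mapsto e^{iD\|b\|_\infty s}\,\Gamma(a+sb)$ is a finite exponential sum with nonnegative frequencies, so it is bounded in the upper half plane. It has modulus at most 1 on $\mathbb R$, and hence also at $s=i$ by the Phragmén–Lindelöf principle. This gives the Bernstein type inequality
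$$\forall\,\theta\in\mathbb C^n,\qquad|\Gamma(\theta)|\leq e^{D\|\operatorname{Im}\theta\|_\infty}. \tag{13}$$

Let $|z|=\rho\geq1$. By (iii) and (12),
$$\int\mu_\theta\,\mathrm d\tau_{\pm z}(\theta)=\beta\pm z\beta g.$$
The multilinear extension of (3) is $F(z_1,\ldots,z_n)=\langle\bigotimes_j(\beta+z_j\beta g),P\rangle$. Consequently, for every $\varepsilon\in\{-1,1\}^n$,
$$z^\Delta F(\varepsilon)=\int\Gamma(\theta)\,\mathrm d\tau_{z\varepsilon_1}(\theta_1)\cdots\mathrm d\tau_{z\varepsilon_n}(\theta_n). \tag{14}$$
This is an average over points with $|\theta_j|=9\rho\lambda=27\rho/k$ for every $j$. Inequality (4) now follows from (13). $\square$

To return to approximate degree, apply Cauchy's estimates to the polynomial (1). For every $\rho>1$ and $d\in\mathbb N$, they give
$$\Big\|\sum_{\ell\geq d}\mathsf{Rad}_\ell F\Big\|_\infty\leq\frac{\rho^{1-d}}{\rho-1}\,\max_{|z|=\rho}\|z^\Delta F\|_\infty. \tag{15}$$
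The following consequence allows a small perturbation, which will be needed in Section 3.

**Lemma 8.** *Let $f$ be a nonconstant Boolean function of $n$ variables and let $d=\widetilde{\deg}(f)$. Suppose that $F,F_0:\{-1,1\}^n\to\mathbb R$ satisfy $\|F_0\|_\infty\leq1$, $fF_0\geq\frac{23}{27}$ on $\mathrm{dom}(f)$ and $\|F-F_0\|_\infty\leq\frac1{100}$. Then*
$$\max_{|z|=30}\|z^\Delta F\|_\infty>e^d.$$

*Proof.* Suppose not, and let $p=\sum_{\ell<d}\mathsf{Rad}_\ell F$. Since $d\geq1$, inequality (15) gives $\|F-p\|_\infty\leq e/29<1/10$. Hence $\|p-F_0\|_\infty<1/9$.

The function $\frac9{10}p$ therefore takes values in $[-1,1]$, and on $\mathrm{dom}(f)$ it satisfies
$$f\cdot\frac9{10}p\geq\frac9{10}\Big(\frac{23}{27}-\frac19\Big)=\frac23.$$
Its degree is less than $d$, which is a contradiction. $\square$

*Proof of Theorem 1.* We may assume that $f$ and $g$ are nonconstant. Let $P_0$ attain $\widetilde{\deg}(f\circ g)$. The polynomial $(3t-t^3)/2$ maps $[-1,1]$ into itself and $[\frac23,1]$ into $[\frac{23}{27},1]$, and it is odd. Thus
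$$P=\frac{3P_0-P_0^3}2 \tag{16}$$
has degree at most $D=3\,\widetilde{\deg}(f\circ g)$, takes values in $[-1,1]$, and satisfies $(f\circ g)P\geq\frac{23}{27}$ on $\mathrm{dom}(f\circ g)$.

Define $F$ by (3). If $\varepsilon\in\mathrm{dom}(f)$, then $f\circ g$ equals $f(\varepsilon)$ on the support of $\nu_{\varepsilon_1}\otimes\cdots\otimes\nu_{\varepsilon_n}$. Lemma 8 therefore applies with $F_0=F$. Comparing its conclusion with (4) gives $810D/k>\widetilde{\deg}(f)$, that is,
$$\widetilde{\deg}(f\circ g)>\frac{\widetilde{\deg}(f)\,\widetilde{\deg}(g)}{2430}.\qquad\square$$

*Proof of Corollary 3.* Let $P$ attain $D=\deg_\eta(f\circ g)$ and define $F$ by (3). Then $\|F\|_\infty\leq1$ and $|F-f|\leq\eta$ on $\mathrm{dom}(f)$.

We may assume that $d=\deg_{\eta+\delta}(f)\geq1$. Put $p=\sum_{\ell<d}\mathsf{Rad}_\ell F$ and $T=\|F-p\|_\infty$. The function $p/(1+T)$ has degree less than $d$, takes values in $[-1,1]$ and is within $2T$ of $F$. Hence $2T>\delta$.

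On the other hand, (4) and (15) with $\rho=2$ give $T\leq2^{1-d}e^{54D/k}$. Since $(\log2)/54>1/80$, inequality (5) follows. $\square$

**Remark 9.** Proposition 6 characterizes approximate degree. If measures with properties (i)–(iii) exist for some $\lambda>0$, then the proof of Theorem 1 with $n=1$ and $f(\varepsilon)=\varepsilon$ gives $\widetilde{\deg}(g)\geq1/(810\lambda)$.

The proofs also allow a different curve in each block. Thus (2) and (5) hold for $f(g_1(x^1),\ldots,g_n(x^n))$, with $\min_j\widetilde{\deg}(g_j)$ in place of $\widetilde{\deg}(g)$.

## 3. Estimates for the approximate factorization norm

In this section, products and functions of matrices are taken entrywise, and $\mathbf 1$ is the matrix of ones. It follows from (6) that
$$\|B\|_\infty\leq\gamma_2(B)=\gamma_2(\overline B),\qquad\gamma_2(\mathbf 1)=1,\qquad\gamma_2(BB')\leq\gamma_2(B)\gamma_2(B'). \tag{17}$$
The unit ball of the dual norm $\gamma_2^*$ is the convex hull of the matrices $(a_xM_{xy}b_y)$ in (6). Tensor products of such matrices have the same form, which gives the well known inequality
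$$\gamma_2^*(\alpha_1\otimes\cdots\otimes\alpha_n)\leq\gamma_2^*(\alpha_1)\cdots\gamma_2^*(\alpha_n). \tag{18}$$

Let $\Sigma_0$ be the set of probability measures on $X\times Y$ and let
$$\Sigma_1=\big\{\alpha\in\mathbb C^{X\times Y}:\ \langle\alpha,\mathbf 1\rangle=1,\ \gamma_2^*(\alpha)\leq1\big\}.$$
Both sets are compact, convex and invariant under conjugation, and $\Sigma_0\subseteq\Sigma_1$. We need a standard fact about numerical ranges in Banach algebras (see [BD71]).

**Lemma 10.** *If a matrix $Q$ satisfies $\operatorname{Re}\langle\alpha,Q\rangle\geq0$ for every $\alpha\in\Sigma_1$, then $\gamma_2\big((Q+t)^{-1}\big)\leq1/t$ for every $t>0$.*

*Proof.* Since $\Sigma_0\subseteq\Sigma_1$, the entries of $Q$ have nonnegative real part, so $B=(Q+t)^{-1}$ is defined. Choose $\xi$ with $\gamma_2^*(\xi)=1$ and $\langle\xi,B\rangle=\gamma_2(B)$. By (17), the matrix $\alpha=\xi B/\gamma_2(B)$ belongs to $\Sigma_1$. Hence
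$$t\leq\operatorname{Re}\langle\alpha,Q+t\rangle=\frac{\operatorname{Re}\langle\xi,\mathbf 1\rangle}{\gamma_2(B)}\leq\frac1{\gamma_2(B)}.\qquad\square$$

The counterpart of Proposition 6 is a curve that is holomorphic in a strip.

**Proposition 11.** *Let $k>3$, $\lambda=3/k$ and $\delta\in(0,1)$. Suppose that $G:X\times Y\to\{-1,1\}$ satisfies*
$$\widetilde\gamma_2(G)>e^k\log(100/\delta). \tag{19}$$
*Then there exist a holomorphic map $\theta\mapsto\mu_\theta$ from $\{|\operatorname{Im}\theta|<1\}$ to $\Sigma_1$, a measure $\beta\in\Sigma_0$ and a real matrix $\varphi$ such that $\mu_\theta\in\Sigma_0$ for $\theta\in\mathbb R$ and*
$$\mu_{\pm i\lambda}=\beta\pm\tfrac i4\varphi,\qquad\sum_{x,y}\big|\varphi(x,y)-\beta(x,y)G(x,y)\big|\leq4\delta. \tag{20}$$

*Proof.* Let $S=\{0<\operatorname{Im}\theta<1\}$ and let $\omega$ be the harmonic measure of $S$ at $i\lambda$. Denote by $H^2\subseteq L_2(\omega)$ the Hardy space transported from the disc by a conformal map that sends $0$ to $i\lambda$. We use the same notation for matrix valued functions.

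Let $\mathcal T$ be the compact convex set of all matrices $\beta+\frac i4\varphi$, where $\beta\in\Sigma_0$ and $\varphi$ is real and obeys the inequality in (20). Consider
$$\mathcal M=\{\mu\in L_2(\omega):\ \mu_\theta\in\Sigma_{\operatorname{Im}\theta}\ \text{for almost every }\theta\in\partial S\},\qquad\mathcal N=\{\mu\in H^2:\ \mu_{i\lambda}\in\mathcal T\}.$$
Both sets are convex. The first is weakly compact and the second is closed.

Suppose that $\mu\in\mathcal M\cap\mathcal N$. As the Poisson integral of its boundary values, $\mu$ takes values in $\Sigma_1$ throughout $S$. It is bounded and has real boundary values almost everywhere on $\mathbb R$, so it extends by Schwarz reflection to $\{|\operatorname{Im}\theta|<1\}$. By continuity, the extension takes values in $\Sigma_0$ on $\mathbb R$, and it has all the required properties. It remains to rule out $\mathcal M\cap\mathcal N=\emptyset$.

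In that case, the Hahn–Banach theorem gives $H\in L_2(\omega)$ such that
$$\sup_{\mu\in\mathcal N}\operatorname{Re}\int\langle\mu,H\rangle\,\mathrm d\omega<\inf_{\mu\in\mathcal M}\operatorname{Re}\int\langle\mu,H\rangle\,\mathrm d\omega=\int\psi\,\mathrm d\omega, \tag{21}$$
where
$$\psi(\theta)=\min_{\alpha\in\Sigma_{\operatorname{Im}\theta}}\operatorname{Re}\langle\alpha,H(\theta)\rangle.$$
Since the supremum in (21) is finite, $H$ annihilates every $\mu\in H^2$ that vanishes at $i\lambda$. The pairing is bilinear, so this means that $H\in H^2$.

Choose a scalar function $h\in H^2$ with $\operatorname{Re}h=\psi$ on $\partial S$ and $h(i\lambda)=\int\psi\,\mathrm d\omega$. Put $Q=H-h\mathbf 1$. For almost every $\theta\in\partial S$,
$$\forall\,\alpha\in\Sigma_{\operatorname{Im}\theta},\qquad\operatorname{Re}\langle\alpha,Q(\theta)\rangle\geq0. \tag{22}$$
In particular, the entries of $Q$ have nonnegative real part on $\partial S$, and therefore in $S$.

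Write $q=Q(i\lambda)$. Testing (21) on constant functions gives $\operatorname{Re}\langle\alpha,q\rangle<0$ for every $\alpha\in\mathcal T$. Taking $\beta$ to be a point mass and optimizing over $\varphi$, we obtain the entrywise inequality
$$G\operatorname{Im}q>4\operatorname{Re}q+4\delta\|\operatorname{Im}q\|_\infty.$$
So $\operatorname{Im}q\neq0$. After multiplying $Q$ by a positive constant, we may assume that
$$\|\operatorname{Im}q\|_\infty=1\qquad\text{and}\qquad G\operatorname{Im}q>4\operatorname{Re}(q+\delta). \tag{23}$$

We now take a truncated logarithm,
$$\Psi=\frac2\pi\big(\log(Q+\delta)-\log(Q+100)\big)=-\frac2\pi\int_\delta^{100}(Q+t)^{-1}\,\mathrm dt.$$
This function is bounded and holomorphic in $S$. The arguments of $Q+\delta$ and $Q+100$ have the same sign and modulus at most $\pi/2$, so $|\operatorname{Im}\Psi|\leq1$. By (22) and Lemma 10, $\gamma_2(\Psi)\leq\log(100/\delta)$ almost everywhere on $\mathbb R+i$. By (23),
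$$G\operatorname{Im}\Psi(i\lambda)>\frac2\pi\Big(\arctan4-\frac1{100}\Big)>\frac56.$$

Let $\chi(\theta)=\cos(k\theta)/\cosh3$. Then $\chi(i\lambda)=1$ and $|\chi|\leq e^k$ on $\overline S$. On $\mathbb R$, the function $\chi$ is real and $|\chi|\leq1/10$. The Poisson formula for $\operatorname{Im}(\chi\Psi)$ reads
$$\operatorname{Im}\Psi(i\lambda)=\int_{\mathbb R}\chi\operatorname{Im}\Psi\,\mathrm d\omega+B,\qquad B=\int_{\mathbb R+i}\operatorname{Im}(\chi\Psi)\,\mathrm d\omega.$$
Thus $\|B-\operatorname{Im}\Psi(i\lambda)\|_\infty\leq1/10$ and $\gamma_2(B)\leq e^k\log(100/\delta)$. The matrix $\frac{10}{11}B$ has entries in $[-1,1]$ and satisfies
$$G\cdot\frac{10}{11}B\geq\frac{10}{11}\Big(\frac56-\frac1{10}\Big)=\frac23.$$
This contradicts (19). $\square$

*Proof of Theorem 4.* Put
$$d=\widetilde{\deg}(f),\qquad k=\tfrac12\log\widetilde\gamma_2(G),\qquad\delta=\frac1{1000n}.$$
If $C$ is large enough, then $k\geq2000$ and $e^k>\log(100/\delta)$, so (19) holds. Let $\mu_\theta$, $\beta$ and $\varphi$ be given by Proposition 11.

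Since $\langle\mu_{i\lambda},\mathbf 1\rangle=1$, we have $\langle\varphi,\mathbf 1\rangle=0$ and hence $|\langle\beta,G\rangle|\leq4\delta$. The measures
$$\nu_{\pm1}=\frac{\beta\pm\beta G}{1\pm\langle\beta,G\rangle}$$
are probability measures on $G^{-1}(\pm1)$. By (20), $\nu_{\pm1}$ is within $8\delta$ of $\beta\pm\varphi$ in the $\ell_1$ norm.

Let $P_0$ attain $\gamma=\widetilde\gamma_2(f\circ G)$ and define $P$ by (16). By (17), $\gamma_2(P)\leq e^D$, where $D=\log\big(2\max\{1,\gamma\}^3\big)$. Set
$$F(z_1,\ldots,z_n)=\Big\langle\bigotimes_{j=1}^n(\beta+z_j\varphi),P\Big\rangle,\qquad F_0(\varepsilon)=\Big\langle\bigotimes_{j=1}^n\nu_{\varepsilon_j},P\Big\rangle.$$
Then $\|F_0\|_\infty\leq1$ and $fF_0\geq\frac{23}{27}$ on $\mathrm{dom}(f)$. Moreover,
$$\|F-F_0\|_\infty\leq(1+8\delta)^n-1<\frac1{100},$$
so Lemma 8 applies.

The function $\Gamma(\theta)=\langle\mu_{\theta_1}\otimes\cdots\otimes\mu_{\theta_n},P\rangle$ is holomorphic on $\{\|\operatorname{Im}\theta\|_\infty<1\}$. It is bounded there by $e^D$, in view of (18), and it is bounded by 1 on $\mathbb R^n$. Apply the three lines theorem to $s\mapsto\Gamma(a+sb)$, where $a,b\in\mathbb R^n$ and $\|b\|_\infty=1$. It shows that (13) holds whenever $\|\operatorname{Im}\theta\|_\infty<1$.

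For $\rho=30$, the circle in Lemma 7 has radius $810/k<1$. By (12) and (20), identity (14) therefore holds for $|z|=30$, and
$$\max_{|z|=30}\|z^\Delta F\|_\infty\leq e^{810D/k}.$$
Lemma 8 now gives $D>dk/810$. Since $dk\geq2000$,
$$3\log\max\{1,\gamma\}>\frac{dk}{810}-\log2\geq\frac{dk}{1200}.$$
This proves (7) with $c=1/7200$. $\square$
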